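\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\real}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Endpoint estimates for semi-stable solutions]
{Endpoint estimates for semi-stable solutions of semilinear elliptic
equations without radial symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider semi-stable solutions of $-\Delta u=g(u)$ in a domain of
$\real^N$, with no symmetry assumption. For every $N\geq 11$ and every
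$g\in C^1(\real)$ we prove that, locally, the Schwarz symmetrization of
$u$ grows at most like $r^{-N/2+\sqrt{N-1}+2}$, which is the optimal rate
of the radial case. Equivalently, $u$ belongs to the weak Lebesgue space
with the endpoint exponent $2N/(N-2\sqrt{N-1}-4)$. When $g\geq0$ we also
estimate the gradient for $N\geq 10$, with the optimal rate if $N\geq 26$.

As an application, the same bounds hold up to the boundary for the
extremal solution of $-\Delta u=\lambda f(u)$ in any smooth bounded convex
domain.
\end{abstract}

\maketitle

\section{Introduction and main results}

Let $B_1$ be the unit ball of $\real^N$ and let $g\in C^1(\real)$. We
study solutions $u\in C^2(B_1)\cap H^1(B_1)$ of
\begin{equation}\label{main}
-\Delta u=g(u)\quad\mbox{in }B_1
\end{equation}
that are semi-stable, in the sense that
\begin{equation}\label{stable}
\int_{B_1}\left(|\nabla v|^2-g'(u)v^2\right)dx\geq 0
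\end{equation}
for all Lipschitz functions $v$ with compact support in $B_1$. We look for
a priori bounds that do not depend on $g$, and we do not assume that $u$
is radial.

The motivation comes from the problem
$$
\left\{
\begin{array}{ll}
-\Delta u=\lambda f(u)\quad & \mbox{in }\Omega,\\
u\geq 0 & \mbox{in }\Omega,\\
u=0 & \mbox{on }\partial\Omega,
\end{array}
\right. \eqno{(P_\lambda)}
$$
in a smooth bounded domain $\Omega\subset\real^N$, where
\begin{equation}\label{hypf}
f\in C^1[0,\infty)\mbox{ is positive, nondecreasing and convex, and }
\lim_{s\to\infty}\frac{f(s)}{s}=\infty .
\end{equation}
For $\lambda$ in a maximal interval $(0,\lambda^\ast)$, with
$\lambda^\ast<\infty$, the problem has a minimal classical solution
$u_\lambda$, and this solution is semi-stable. As
$\lambda\uparrow\lambda^\ast$, the functions $u_\lambda$ increase to a weak
solution $u^\ast\in L^1(\Omega)$, known as the extremal solution (see
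\cite{BV,Dup}).

Cabr\'e, Figalli, Ros-Oton and Serra \cite{CFRS} proved that $u^\ast$ is
bounded if $N\leq 9$. For $N\geq 10$ it may be unbounded, and one wants to
know how singular it can be. In the ball, Cabr\'e and Capella \cite{CC}
answered this question up to a logarithmic factor, which Villegas
\cite{V} then removed.

\begin{theorem}[\cite{V}]\label{radial}
Let $\Omega=B_1$ and let $f$ satisfy \eqref{hypf}. There is a constant $C$
such that, for $0<r\leq 1$,
\begin{enumerate}
\item[i)] $u^\ast(r)\leq C\,|\log r|$ if $N=10$,
\item[ii)] $u^\ast(r)\leq C\,\big(r^{-N/2+\sqrt{N-1}+2}-1\big)$ if
$N\geq 11$,
\item[iii)] $|\partial_r^j u^\ast(r)|\leq C\,r^{-N/2+\sqrt{N-1}+2-j}$ if
$N\geq 10$ and $j\in\{1,2,3\}$.
\end{enumerate}
\end{theorem}

Without symmetry the singularities need not lie at a prescribed point, so
the natural counterpart of these bounds is a bound for the Schwarz
symmetrization. For a measurable function $v$ on a bounded set $D$ we put
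$$
v^\#(r)=\inf\big\{s\geq0:\ |\{x\in D:|v(x)|>s\}|\leq|B_r|\big\},\qquad r>0 .
$$
If $v$ is nonnegative and radially decreasing in a ball, then $v^\#$ is its
profile. For $0<\gamma<N$, the inequality $v^\#(r)\leq Kr^{-\gamma}$ for
all $r>0$ says that $v$ lies in the weak Lebesgue space
$L^{N/\gamma,\infty}(D)$. Up to a factor depending on $N$ and $\gamma$, it
is equivalent to
\begin{equation}\label{weak}
\int_E|v|\,dx\leq K\,|E|^{1-\gamma/N}\quad\mbox{for every measurable }
E\subset D .
\end{equation}
Thus the exponents suggested by Theorem \ref{radial} for $u^\ast$ and
$\nabla u^\ast$ are
$$
p_N=\frac{2N}{N-2\sqrt{N-1}-4},\qquad q_N=\frac{2N}{N-2\sqrt{N-1}-2}.
$$

Let us recall what is known in the nonradial case. Cabr\'e and Sanch\'on
\cite{CS} obtained $u^\ast\in L^{2N/(N-4)}(\Omega)$ in convex domains.
Estimates in Morrey spaces were proved in \cite{CFRS}, brought to the
endpoint by Peng, Zhang and Zhou \cite{PZZ}, and extended to sign-changing
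nonlinearities by Huang, Zhou and Zou \cite{HZZ}. For $N=10$ they give a
BMO bound, and hence the symmetrized form of item i), by the
John--Nirenberg inequality. For $N\geq 11$ they give $L^p$ bounds only for
$p\leq 2p_N/q_N$. Indeed, the embedding that turns Morrey bounds into the
full range $p<p_N$ for radial functions is false in general
\cite{CCh}, and the validity of this range was left open in
\cite[Sect.~7]{CFRS}. An interior estimate for $p<p_N$ is announced, as
forthcoming work, in the remark after \cite[Th.~1.4]{HZZ}. We have not seen
that work, and the announcement does not cover the endpoint. As for the
gradient, the best exponent we know of for $g\geq0$ and $N\geq10$ is
$2+4/(N-2\sqrt{N-1}-2)$, given in \cite[Th.~1.1]{HZZ}.

We prove that the radial rate for $u^\ast$ holds without any loss in every
dimension $N\geq11$, and that the radial rate for $\nabla u^\ast$ holds
when $N\geq 26$.

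\begin{theorem}\label{extremal}
Let $\Omega\subset\real^N$ be a smooth bounded convex domain, let $f$
satisfy \eqref{hypf}, and let $u^\ast$ be the extremal solution of
$(P_\lambda)$. For every $r>0$:
\begin{enumerate}
\item[i)] If $N\geq 11$, then
$(u^\ast)^\#(r)\leq C\,r^{-N/2+\sqrt{N-1}+2}$.
\smallskip
\item[ii)] If $N\geq 26$, then
$|\nabla u^\ast|^\#(r)\leq C\,r^{-N/2+\sqrt{N-1}+1}$.
\smallskip
\item[iii)] If $10\leq N\leq 25$, then
$|\nabla u^\ast|^\#(r)\leq C\,r^{-N/2+\sqrt{2N-3}-1}$.
\end{enumerate}
Here $C=C_\Omega\Vert u^\ast\Vert_{L^1(\Omega)}$, and $C_\Omega$ depends only
on $\Omega$. If $\Omega$ is not convex, the same estimates hold for the
restriction of $u^\ast$ to any compact subset of $\Omega$, with a constant
that also depends on this subset.
\end{theorem}

\begin{remark}\label{optimal}
Items i) and ii) state that $u^\ast\in L^{p_N,\infty}(\Omega)$ and
$\nabla u^\ast\in L^{q_N,\infty}(\Omega)$, and both are optimal. By
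\cite{BV}, if $N\geq 11$, $\Omega=B_1$ and $f(u)=(1+u)^p$ with
$p=(N-2\sqrt{N-1})/(N-2\sqrt{N-1}-4)$, then
$u^\ast(x)=|x|^{-N/2+\sqrt{N-1}+2}-1$. So the right-hand sides cannot be
multiplied by any factor that tends to zero with $r$, and in general
$u^\ast\notin L^{p_N}$ and $\nabla u^\ast\notin L^{q_N}$.
\end{remark}

Theorem \ref{extremal} follows from two interior estimates for
\eqref{main}. In the first one, nothing is required of the sign or the
shape of the nonlinearity.

\begin{theorem}\label{principal}
Let $N\geq 11$, $g\in C^1(\real)$, and let $u\in C^2(B_1)\cap H^1(B_1)$ be
a semi-stable solution of \eqref{main}. Then the restriction of $u$ to
$B_{1/2}$ satisfies
$$
u^\#(r)\leq M_N\,\Vert u\Vert_{H^1(B_1\setminus\overline{B_{1/2}})}\,
r^{-N/2+\sqrt{N-1}+2}\qquad\forall r>0,
$$
where $M_N$ depends only on $N$.
\end{theorem}

\begin{theorem}\label{gradient}
Let $N\geq 10$, let $g\in C^1(\real)$ be nonnegative, and let
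$u\in C^2(B_1)\cap H^1(B_1)$ be a semi-stable solution of \eqref{main}.
Then the restriction of $|\nabla u|$ to $B_{1/2}$ satisfies the following
for all $r>0$, with $M_N'$ depending only on $N$:
\begin{enumerate}
\item[i)] If $N\geq26$, then
$|\nabla u|^\#(r)\leq M_N'\Vert\nabla u\Vert_{L^2(B_1\setminus B_{1/2})}\,
r^{-N/2+\sqrt{N-1}+1}$.
\smallskip
\item[ii)] If $N\leq25$, then
$|\nabla u|^\#(r)\leq M_N'\Vert\nabla u\Vert_{L^2(B_1\setminus B_{1/2})}\,
r^{-N/2+\sqrt{2N-3}-1}$.
\end{enumerate}
\end{theorem}

\begin{remark}
The minimal solutions in the example of Remark \ref{optimal} show that
Theorem \ref{principal} and item i) of Theorem \ref{gradient} are optimal.
The hypothesis $g\geq0$ cannot be removed from Theorem \ref{gradient}:
without it, the $H^1$ norm controls no $L^q$ norm of the gradient with
$q>2$, by \cite[Th.~1.3 (ii)]{HZZ}.
\end{remark}

\begin{remark}
For $10\leq N\leq 25$ our gradient exponent $2N/(N+2-2\sqrt{2N-3})$ is
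larger than that of \cite{HZZ}, but smaller than $q_N$. For instance, when
$N=25$ the exponent of \cite{HZZ} is about $2.30$, ours is about $3.76$,
and $q_N$ is about $3.79$. We do not know whether the radial rate for the
gradient holds in these dimensions. We do not treat derivatives of order
two and three, nor the behavior near a nonconvex boundary.
\end{remark}

The main tool is Lemma \ref{essential}, which bounds the curvature of the
level sets of $u$ on an arbitrary union of balls by much less than the sum
of the bounds for the individual balls. Its proof starts from two known
choices in \eqref{stable}: the function $|\nabla u|$ of Sternberg and
Zumbrun \cite{SZ}, and the function $x\cdot\nabla u$ of \cite{CFRS}, each
multiplied by a power of $|x|$ as in \cite{CC,V,PZZ}. We place a
combination of them at each center, and we test \eqref{stable} with the
$\ell^k$ norm of the resulting family, for a suitable $k>2$. To pass from
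the curvature to $u$ we use a form of Cabr\'e's Hardy inequality on level
sets \cite{C19}.

In Section \ref{two} we state Lemma \ref{essential} and deduce from it
Theorems \ref{principal}, \ref{gradient} and \ref{extremal}. Section
\ref{three} contains the construction of the test functions and the proof
of the lemma.

\section{Proof of the main results}\label{two}

Until the proof of Theorem \ref{gradient} is complete, and again in
Section \ref{three}, $u\in C^2(B_1)\cap H^1(B_1)$ is a semi-stable solution
of \eqref{main}, and $C,c$ denote positive constants depending only on $N$.
We write
$$
w=|\nabla u|,\qquad \cE=\Vert\nabla u\Vert_{L^2(B_1\setminus B_{1/2})} .
$$
On $\{w>0\}$ we set $\nu=\nabla u/w$ and $\Pi=I-\nu\otimes\nu$. For a vector
$X$ we put $X_\nu=X\cdot\nu$ and $X_T=\Pi X$. We also define
$$
A=\frac{\Pi\,D^2u\,\Pi}{w},\qquad a=\frac{\Pi\,D^2u\,\nu}{w},\qquad
H=\operatorname{tr}A .
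$$
Then $|H|\leq\sqrt{N-1}\,|A|$, and
\begin{equation}\label{hessian}
D^2u=u_{\nu\nu}\,\nu\otimes\nu+w\,(A+a\otimes\nu+\nu\otimes a),\qquad
D\nu=A+a\otimes\nu .
\end{equation}
The Sternberg--Zumbrun quantity $\cA\geq0$ is given by
$$
\cA^2=w^2|D\nu|^2=w^2(|A|^2+|a|^2)=|D^2u|^2-|\nabla w|^2
$$
on $\{w>0\}$, and $\cA=0$ on $\{w=0\}$. Given a point $y$, let $z=x-y$ and
consider the $C^1$ field $Z=w^2z-(z\cdot\nabla u)\nabla u$, which equals
$w^2z_T$ where $w>0$. Its divergence is
$(N-1)w^2+z\cdot D^2u\,\nabla u-(z\cdot\nabla u)\Delta u$. This vanishes
where $w=0$, and by \eqref{hessian},
\begin{equation}\label{divZ}
\dv Z=w^2\,(N-1+a\cdot z_T-Hz_\nu)\quad\mbox{on }\{w>0\}.
\end{equation}

We shall work with two choices of a pair of exponents $(\sigma,k)$:
\begin{enumerate}
\item[(I)] $11\leq N\leq25$, \ $\sigma=\sqrt{N-1}$, \ $k=\sigma-1$.
\smallskip
\item[(II)] $N\geq10$, \ $\sigma=\min\{\sqrt{N-1},\sqrt{2N-3}-2\}$, \ and
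$k$ is a fixed number, depending only on $N$, with
$N/(\sigma+1)<k<(N-3)/\sigma$.
\end{enumerate}
In case (I) we have $3<\sigma<5$, and so
$k(\sigma+2)=N+\sigma-3>N$. In case (II) we have $\sigma=\sqrt{N-1}$ exactly
when $N\geq26$. The interval for $k$ is nonempty because
$3(\sigma+1)\leq3\sqrt{2N-3}-3<N$, the last inequality being
$(N-6)^2>0$. In both cases
\begin{equation}\label{exponents}
k>2,\qquad k>\frac{N}{\sigma+2},\qquad 2<2\sigma+2<N,\qquad\sigma>1 .
\end{equation}

\begin{lemma}\label{essential}
Let $(\sigma,k)$ be as in {\rm (I)} or {\rm (II)}. For every finite family
of balls $B_{r_i}(y_i)$ with centers in $B_{3/4}$,
\begin{equation}\label{packing}
\int_{B_{7/8}\cap\,\bigcup_iB_{r_i}(y_i)}\cA^2\,dx\leq
C\,\cE^2\Big(\sum_i r_i^{k\sigma}\Big)^{2/k}.
\end{equation}
\end{lemma}

The proof is given in Section \ref{three}. Adding up the estimates for the
individual balls would only give \eqref{packing} with $k=2$. The gain
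$k>2$ is used through the following consequence.

\begin{proposition}\label{average}
Let $(\sigma,k)$ be as in {\rm (I)} or {\rm (II)}, and put
$\alpha=N(1-2/k)$. If $E\subset B_{1/2}$ has measure $R^N>0$ and
$0<r\leq1/4$, then
$$
\frac1{|E|}\int_E\int_{B_r(y)}\cA^2\,dx\,dy\leq
C\,\cE^2\,r^{2\sigma}\min\{1,r/R\}^{\alpha}.
$$
\end{proposition}

\begin{proof}
The bound $C\cE^2r^{2\sigma}$ is \eqref{packing} for one ball. For $s>0$ let
$$E_s=\{x:\ |E\cap B_r(x)|>s\}\subset B_{3/4}.$$
Choose a maximal set of points $y_i\in E_s$ at mutual distances at least
$2r$. The balls $B_r(y_i)$ are disjoint, so there are at most $|E|/s$ of
them, while the balls $B_{2r}(y_i)$ cover $E_s$. By Fubini's theorem and
Lemma \ref{essential},
$$
\int_E\int_{B_r(y)}\cA^2\,dx\,dy=\int_0^{|B_r|}\!\!\int_{E_s}\cA^2\,dx\,ds
\leq C\cE^2r^{2\sigma}\int_0^{|B_r|}\Big(\frac{|E|}{s}\Big)^{2/k}ds .
$$
Since $k>2$, the last expression is at most
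$C\cE^2r^{2\sigma}|E|\,(r/R)^\alpha$.
\end{proof}

We also need to control the energy in the whole ball. By
\cite[Lem.~2.1]{CFRS}, every Lipschitz function $\eta$ with compact support
in $B_1$ satisfies
$$
\int_{B_1}\big((N-2)\eta^2+x\cdot\nabla\eta^2\big)w^2\,dx\leq
\int_{B_1}\big(2(x\cdot\nabla u)\nabla u\cdot\nabla\eta^2
+(x\cdot\nabla u)^2|\nabla\eta|^2\big)dx .
$$
Taking $\eta=1$ in $B_{1/2}$, and then using Poincar\'e's inequality, we get
\begin{equation}\label{annulus}
\Vert\nabla u\Vert_{L^2(B_1)}\leq C\cE,\qquad
\Vert u\Vert_{L^2(B_1)}\leq
C\Vert u\Vert_{H^1(B_1\setminus\overline{B_{1/2}})}.
\end{equation}

The next lemma is a variant of the Hardy inequality of \cite{C19}.

\begin{lemma}\label{hardy}
Let $0<\mu<N-1$, $y\in B_{1/2}$ and $0<r\leq1/8$. Then
$$
\int_{B_r(y)}w^2\,dx\leq C_{N,\mu}\,r^\mu\Big(\cE^2+
\int_{B_{1/4}(y)}\max\{r,|x-y|\}^{2-\mu}\cA^2\,dx\Big).
$$
\end{lemma}

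\begin{proof}
Let $\theta=\max\{r,|z|\}^{-\mu}$, and let $0\leq\chi\leq1$ be a cutoff
function supported in $B_{1/4}(y)$ and equal to $1$ in $B_{1/8}(y)$. We have
$Z\cdot\nabla\theta\geq-\mu\theta w^2$, and \eqref{divZ} gives
$\dv Z\geq(N-1)w^2-\sqrt{N-1}\,|z|\,w\cA$. Since
$\int\dv(\chi\theta Z)\,dx=0$,
$$
(N-1-\mu)\int\chi\theta w^2\,dx\leq
\sqrt{N-1}\int\chi\theta|z|\,w\cA\,dx+C\int_{B_1}w^2\,dx .
$$
We conclude by Young's inequality and \eqref{annulus}.
\end{proof}

In the next two proofs, $E\subset B_{1/2}$ is a set of measure $R^N>0$, so
that $R<1$. The radii $r$ and $\rho$ run over powers of $1/2$. For $v\geq0$,
splitting $B_{1/8}(y)$ into dyadic annuli and applying the Cauchy--Schwarz
inequality twice gives
\begin{equation}\label{riesz}
\frac1{|E|}\int_E\int_{B_{1/8}(y)}\frac{v(x)\,dx\,dy}{|x-y|^{N-1}}\leq
C\sum_{r\leq1/8}r^{1-N/2}
\Big(\frac1{|E|}\int_E\int_{B_r(y)}v^2\,dx\,dy\Big)^{1/2}.
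\end{equation}

\begin{proof}[Proof of Theorem \ref{principal}]
We use the pair (I) if $N\leq25$ and the pair (II) if $N\geq26$. Thus
$\sigma=\sqrt{N-1}$, and $\gamma=N/2-\sigma-2$ is positive. The inequality
$k>N/(\sigma+2)$ means that $\alpha>2\gamma$. Fix $\beta$, depending only on
$N$, with
$$2\gamma<\beta<\min\{\alpha,2\gamma+1\},$$
and let $\mu=\beta+2\sigma+2$. Then $N-2<\mu<N-1$. By Lemma \ref{hardy} and
Proposition \ref{average}, for $r\leq1/8$,
\begin{align*}
\frac1{|E|}\int_E\int_{B_r(y)}w^2\,dx\,dy
&\leq C\cE^2r^\mu\Big(1+\sum_{r\leq\rho\leq1/4}
\rho^{-\beta}\min\{1,\rho/R\}^\alpha\Big)\\
&\leq C\cE^2r^\mu\max\{r,R\}^{-\beta}
=C\cE^2r^{2\sigma+2}\min\{1,r/R\}^\beta ,
\end{align*}
where we have used $0<\beta<\alpha$. For $y\in B_{1/2}$ we have the standard
bound
$$
|u(y)|\leq C\Vert u\Vert_{L^2(B_1)}+
C\int_{B_{1/8}(y)}\frac{w(x)}{|x-y|^{N-1}}\,dx .
$$
We average it over $E$ and apply \eqref{riesz} with $v=w$. Since
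$0<\gamma<\beta/2$, it follows from \eqref{annulus} that
\begin{align*}
\frac1{|E|}\int_E|u|\,dy&\leq C\Vert u\Vert_{L^2(B_1)}+
C\cE\sum_{r\leq1/8}r^{-\gamma}\min\{1,r/R\}^{\beta/2}\\
&\leq C\Vert u\Vert_{H^1(B_1\setminus\overline{B_{1/2}})}\,R^{-\gamma}.
\end{align*}
This is \eqref{weak}, and the theorem is proved.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gradient}]
Let $\kappa(x)$ be the positive part of the largest eigenvalue of $D^2u(x)$.
Since $g\geq0$, on $\{w>0\}$ we have
$$u_{\nu\nu}=-g(u)-wH\leq\sqrt{N-1}\,\cA ,$$
and hence $\kappa\leq C\cA$ by \eqref{hessian}. On $\{w=0\}$ we have
$D^2u=0$ almost everywhere. Thus $\kappa\leq C\cA$ almost everywhere in
$B_1$. For $y\in B_{1/2}$, a unit vector $e$ and $0<\ell<1/8$,
$$
(e\cdot\nabla u(y))^+\leq w(y-\ell e)+\int_0^{1/8}\kappa(y-se)\,ds .
$$
Integrating with respect to $\ell^{N-1}d\ell\,de$ and using
\eqref{annulus}, we obtain
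$$
w(y)\leq C\cE+C\int_{B_{1/8}(y)}\frac{\cA(x)}{|x-y|^{N-1}}\,dx .
$$

Now take the pair (II), and put $\gamma'=N/2-\sigma-1>0$. The inequality
$k>N/(\sigma+1)$ means that $\gamma'<\alpha/2$. By \eqref{riesz} with
$v=\cA$ and Proposition \ref{average},
$$
\frac1{|E|}\int_Ew\,dy\leq
C\cE\Big(1+\sum_{r\leq1/8}r^{-\gamma'}\min\{1,r/R\}^{\alpha/2}\Big)
\leq C\cE R^{-\gamma'} .
$$
In view of \eqref{weak} and the value of $\sigma$, this proves both items.
\end{proof}

Near the boundary of a convex domain we rely on the moving planes method.

\begin{lemma}\label{boundary}
Let $\Omega$ be a smooth bounded convex domain, and let $f$ satisfy
\eqref{hypf}. There are $d>0$ and $C_\Omega$, depending only on $\Omega$,
such that for $0<\lambda<\lambda^\ast$,
$$
u_\lambda(x)+|\nabla u_\lambda(x)|\leq
C_\Omega\Vert u_\lambda\Vert_{L^1(\Omega)}
\quad\mbox{if }\dist(x,\partial\Omega)<d .
$$
\end{lemma}

\begin{proof}
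We use the following known fact (see \cite[Prop.~3.2]{C10}). There are
$d,c_0>0$, depending only on $\Omega$, such that for each $x\in\Omega$ with
$\dist(x,\partial\Omega)<2d$ there is a set $I_x\subset\Omega$ with
$|I_x|\geq c_0$ on which $u_\lambda\geq u_\lambda(x)$. In particular,
$u_\lambda(x)\leq\Vert u_\lambda\Vert_{L^1(\Omega)}/c_0$.

Let $\phi_1>0$ be a first Dirichlet eigenfunction of $-\Delta$ in $\Omega$,
with eigenvalue $\lambda_1$. Since $|I_x|\geq c_0$, we have
$\int_{I_x}\phi_1\geq c_1>0$, with $c_1$ independent of $x$ and
$u_\lambda$. As $f$ is positive and nondecreasing,
$$
c_1\lambda f(u_\lambda(x))\leq\int_\Omega\lambda f(u_\lambda)\phi_1
=\lambda_1\int_\Omega u_\lambda\phi_1 .
$$
So both $u_\lambda$ and $\Delta u_\lambda$ are bounded by
$C_\Omega\Vert u_\lambda\Vert_{L^1(\Omega)}$ within distance $2d$ of the
boundary. The gradient bound follows from the local $W^{2,p}$ estimates
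for the Dirichlet problem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{extremal}]
Extend $\lambda f$ to a nonnegative $C^1$ function on $\real$. By
\cite[Th.~1.2]{CFRS}, a semi-stable $C^2$ solution of \eqref{main} with
$g\geq0$ satisfies
$\Vert\nabla u\Vert_{L^2(B_{1/2})}\leq C\Vert u\Vert_{L^1(B_1)}$. Hence the
$H^1$ norm of $u_\lambda$ on each open set compactly contained in $\Omega$
is bounded by a multiple of $\Vert u^\ast\Vert_{L^1(\Omega)}$, uniformly in
$\lambda$ and $f$.

Let $D\subset\Omega$ be compact. Cover it by finitely many balls whose
doubles are compactly contained in $\Omega$, and apply Theorems
\ref{principal} and \ref{gradient}, after rescaling, in these doubles. We
obtain \eqref{weak} on $D$ for $u_\lambda$ and for $|\nabla u_\lambda|$, with
the exponents in the statement and with
$K=C_{\Omega,D}\Vert u^\ast\Vert_{L^1(\Omega)}$. If $\Omega$ is convex, we
take $D=\{x\in\Omega:\dist(x,\partial\Omega)\geq d\}$, and Lemma
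\ref{boundary} extends these inequalities to all of $\Omega$.

Finally, as $\lambda\uparrow\lambda^\ast$ we have $u_\lambda\uparrow u^\ast$
and $\nabla u_\lambda\rightharpoonup\nabla u^\ast$ weakly in
$L^2_{\rm loc}(\Omega)$. By lower semicontinuity, \eqref{weak} passes to the
limit.
\end{proof}

\section{A family of test functions}\label{three}

This section is devoted to the proof of Lemma \ref{essential}. Let
$L=\Delta+g'(u)$. By elliptic regularity, $u\in W^{3,p}_{\rm loc}(B_1)$ for
all $p<\infty$, and $L\partial_ju=0$. In Lemmas \ref{one} and \ref{several}
we work in the open set $\{w>0\}$, away from the centers, and the identities
hold almost everywhere. We put
$$
\eps=\frac{\sigma-3}{\sigma+1}\ \mbox{ in case (I)},\qquad
\eps=1\ \mbox{ in case (II)} .
$$
Given a center $y$, and with $z=x-y$, define
$$
\zeta=\frac{z}{|z|^2},\qquad t=\frac{z_\nu}{|z|},\qquad
h=\eps+(1-\eps)t^2\in[\eps,1],
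$$
\begin{equation}\label{defxi}
\xi_y=|z|^{-\sigma}w\sqrt h,\qquad
\Psi_y=(\sigma+1)\zeta+\frac{\zeta_T-\zeta_\nu\nu}{h},
\end{equation}
and
$$
S=A-\zeta_\nu\Pi+(a+\zeta_T)\otimes\nu,\qquad
|S|^2=|A-\zeta_\nu\Pi|^2+|a+\zeta_T|^2 .
$$
The matrix $S$ and the vector $\zeta_T$ vanish when $u$ is radial about $y$.
Differentiating $t$ and using \eqref{hessian}, we find
$\nabla t=S^{\top}z_T/|z|$. In particular,
\begin{equation}\label{gradt}
|\nabla t|^2\leq(1-t^2)\,|S|^2 .
\end{equation}

\begin{lemma}\label{one}
We have $\xi_yL\xi_y+\dv(\xi_y^2\Psi_y)=\xi_y^2\,\cG_y$, where
$$
\cG_y=\frac\eps h|S|^2+\frac{\eps(1-\eps)}{h^2}|\nabla t|^2
+\frac{(\sigma-1)(\sigma-3)}{h}|\zeta_T|^2
$$
in case {\rm (I)}, and
\begin{equation}\label{GII}
\cG_y=|S|^2+(N-1-\sigma^2)\zeta_\nu^2
+\big(2N-3-(\sigma+2)^2\big)|\zeta_T|^2
\end{equation}
in case {\rm (II)}. All the coefficients are nonnegative.
\end{lemma}

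\begin{proof}
Let $\varphi=|z|^{-\sigma}w$. We use twice the identity
\begin{equation}\label{product}
v\eta\,L(v\eta)-\dv(v^2\eta\nabla\eta)=\eta^2\,vLv-v^2|\nabla\eta|^2 .
\end{equation}
First take $v=w$ and $\eta=|z|^{-\sigma}$. Since $wLw=\cA^2$, we get
$$
\varphi L\varphi+\dv(\sigma\varphi^2\zeta)
=\varphi^2\big(|A|^2+|a|^2-\sigma^2|\zeta|^2\big).
$$
As $\varphi^2\zeta_T=|z|^{-2\sigma-2}Z$, formula \eqref{divZ} gives
$$
\dv(\varphi^2\zeta_T)=\varphi^2\big((N-1)|\zeta|^2+a\cdot\zeta_T-H\zeta_\nu
-(2\sigma+2)|\zeta_T|^2\big).
$$
We add twice this equality to the previous one and complete the squares:
\begin{multline}\label{first}
\varphi L\varphi+
\dv\big(\varphi^2((\sigma+1)\zeta+\zeta_T-\zeta_\nu\nu)\big)\\
=\varphi^2\Big(|S|^2+(N-1-\sigma^2)\zeta_\nu^2
+\big(2N-3-(\sigma+2)^2\big)|\zeta_T|^2\Big).
\end{multline}
This proves the lemma in case (II).

In case (I) we also take $v=z\cdot\nabla u$ and $\eta=|z|^{-\sigma-1}$, so
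that $v\eta=t\varphi$. Here $Lv=2\Delta u$, and the Pohozaev identity reads
$$
2v\Delta u=\dv(2v\nabla u-w^2z)+(N-2)w^2 .
$$
Moreover,
$$
-v^2\eta\nabla\eta-\eta^2(2v\nabla u-w^2z)
=\varphi^2\big((\sigma+1)t^2\zeta+\zeta_T-\zeta_\nu\nu\big).
$$
Therefore \eqref{product} yields
\begin{equation}\label{second}
\begin{split}
t\varphi\,L(t\varphi)&+
\dv\big(\varphi^2((\sigma+1)t^2\zeta+\zeta_T-\zeta_\nu\nu)\big)\\
&=(N-2)\eta^2w^2-v^2|\nabla\eta|^2-\nabla\eta^2\cdot(2v\nabla u-w^2z)\\
&=\varphi^2\big((N-2\sigma-4)|\zeta|^2-(\sigma+1)(\sigma-3)\zeta_\nu^2\big)\\
&=(\sigma+1)(\sigma-3)\,\varphi^2|\zeta_T|^2,
\end{split}
\end{equation}
since $N=\sigma^2+1$. Now $\xi_y^2=V_1^2+V_2^2$, with
$V_1=\sqrt\eps\,\varphi$ and $V_2=\sqrt{1-\eps}\,t\varphi$. Hence
\begin{align*}
\xi_yL\xi_y&=V_1LV_1+V_2LV_2+\xi_y^{-2}|V_1\nabla V_2-V_2\nabla V_1|^2\\
&=\eps\,\varphi L\varphi+(1-\eps)\,t\varphi L(t\varphi)
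+\eps(1-\eps)\,\varphi^2|\nabla t|^2/h .
\end{align*}
It remains to add $\eps$ times \eqref{first} to $1-\eps$ times
\eqref{second}, and to recall that $\varphi^2=\xi_y^2/h$. The two vector
fields combine into $\xi_y^2\Psi_y$, and the coefficient of
$\varphi^2|\zeta_T|^2$ is
\[
\eps(\sigma+1)(\sigma-5)+(1-\eps)(\sigma+1)(\sigma-3)
=(\sigma-1)(\sigma-3).\qedhere
\]
\end{proof}

We now fix finitely many centers $y_i$ and weights $c_i>0$. A subscript $i$
refers to the center $y_i$. Define
$$
\xi=\Big(\sum_ic_i\,\xi_i^k\Big)^{1/k},\qquad
\pi_i=\frac{c_i\,\xi_i^k}{\xi^k},\qquad
\langle X_i\rangle=\sum_i\pi_iX_i,\qquad\Psi=\langle\Psi_i\rangle,
$$
and
$$
W=\sum_ic_i|z_i|^{-k\sigma},\qquad
m=-\frac{\nabla W}{k\sigma W}=\sum_i\frac{c_i|z_i|^{-k\sigma}}{W}\,\zeta_i .
$$
Since $\eps\leq h_i\leq1$, we have
\begin{equation}\label{compare}
\eps\,w^2W^{2/k}\leq\xi^2\leq w^2W^{2/k},\qquad
\frac{c_i|z_i|^{-k\sigma}}{W}\leq\eps^{-k/2}\pi_i .
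\end{equation}

\begin{lemma}\label{several}
Define $\cT$ by $\xi L\xi+\dv(\xi^2\Psi)=\xi^2\,\cT$. Then $\cT\geq0$, and
there is $\delta\in(0,1]$, depending only on $N$, such that
\begin{equation}\label{coercive}
\cT+2\delta\,m\cdot\Psi-\delta^2|m|^2\geq c\,|D\nu|^2 .
\end{equation}
In particular, $\delta$ and $c$ do not depend on the centers, on their
number, or on the weights.
\end{lemma}

\begin{proof}
Let $G_i=\nabla\log\xi_i-\nabla\log\xi$. Then $\langle G_i\rangle=0$ and
$\nabla\pi_i=k\pi_iG_i$. Using
$L\xi/\xi=g'(u)+\Delta\log\xi+|\nabla\log\xi|^2$ and
$\nabla\log\xi=\langle\nabla\log\xi_i\rangle$, we compute
$$
\frac{L\xi}{\xi}=\Big\langle\frac{L\xi_i}{\xi_i}+(k-1)|G_i|^2\Big\rangle,
$$
$$
\frac{\dv(\xi^2\Psi)}{\xi^2}=\Big\langle
\frac{\dv(\xi_i^2\Psi_i)}{\xi_i^2}+(k-2)\,G_i\cdot\Psi_i\Big\rangle .
$$
For a single center, \eqref{defxi} gives $\Psi_y=\sigma\zeta+\Theta$ and
$\nabla\log\xi_y=\nabla\log w-\sigma\zeta+\Lambda$, where
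$$
\Theta=\frac{1+h}{h}\,\zeta_T-\frac{1-h}{h}\,\zeta_\nu\nu,\qquad
\Lambda=\frac{(1-\eps)\,t}{h}\,\nabla t .
$$
Thus $\Psi_i$ differs from $-G_i+\Theta_i+\Lambda_i$ by a vector that does
not depend on $i$. Since $\langle G_i\rangle=0$, Lemma \ref{one} leads to
\begin{equation}\label{T}
\cT=\big\langle\cG_i+|G_i|^2+(k-2)\,G_i\cdot(\Theta_i+\Lambda_i)\big\rangle .
\end{equation}

\smallskip
$\bullet$ \emph{Case} (I). Fix a center and write $\cG_y=\cG'+\cG''$, where
$$\cG''=(\sigma-1)(\sigma-3)|\zeta_T|^2/h .$$
From \eqref{gradt} and the equality $h+(1-\eps)(1-t^2)=1$ we get
$(1-t^2)\,\cG'\geq\eps|\nabla t|^2/h^2$. Hence
$$
|\Lambda|^2\leq\frac{(1-\eps)^2}{\eps}\,t^2(1-t^2)\,\cG'
\leq\frac{(1-\eps)^2}{4\eps}\,\cG'
=\frac{4}{(\sigma+1)(\sigma-3)}\,\cG' .
$$
Next, $(1-h)^2\zeta_\nu^2=(1-h)(h-\eps)|\zeta_T|^2$, and so
$$
|\Theta|^2=\Big(\frac{1-\eps}{h}+3+\eps\Big)\frac{|\zeta_T|^2}{h}
\leq\frac{(1+\eps)^2}{\eps}\,\frac{|\zeta_T|^2}{h}
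=\frac{4(\sigma-1)}{(\sigma+1)(\sigma-3)^2}\,\cG'' .
$$
As $k-2=\sigma-3$, the Cauchy--Schwarz inequality gives
$$
\frac{(k-2)^2}{4}\,|\Theta+\Lambda|^2\leq
\frac{(\sigma-3)+(\sigma-1)}{\sigma+1}\,(\cG'+\cG'').
$$
Completing the square in $G_i$ in \eqref{T}, we arrive at
\begin{equation}\label{TI}
\cT\geq\frac{5-\sigma}{\sigma+1}\,\langle\cG_i\rangle
\geq c\,\big\langle|S_i|^2+|\zeta_{i,T}|^2\big\rangle\geq0 .
\end{equation}

Let $\bar H=H/(N-1)$. Taking the trace of $A-\zeta_{i,\nu}\Pi$ shows that
$|S_i|^2\geq(N-1)(\bar H-\zeta_{i,\nu})^2$. Hence
$\langle|\zeta_i-\bar H\nu|^2\rangle\leq C\cT$. We also have
$|\Theta_i|\leq C|\zeta_{i,T}|$ and $|D\nu|\leq|S_i|+\sqrt{N-1}\,|\zeta_i|$.
Together with \eqref{compare} and \eqref{TI}, these facts imply
$$
|m-\bar H\nu|^2+|\Psi-\sigma\bar H\nu|^2\leq C\cT,\qquad
|D\nu|^2\leq C(\cT+\bar H^2).
$$
Consequently $2m\cdot\Psi\geq\sigma\bar H^2-C\cT$ and
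$|m|^2\leq2\bar H^2+C\cT$. For $0<\delta\leq1$ the left-hand side of
\eqref{coercive} is therefore at least
$(1-C\delta)\cT+\delta(\sigma-2\delta)\bar H^2$, and it suffices to take
$\delta$ small.

\smallskip
$\bullet$ \emph{Case} (II). Now $h_i=1$, $\Lambda_i=0$,
$\Theta_i=2\zeta_{i,T}$, $m=\langle\zeta_i\rangle$ and
$G_i=-\sigma(\zeta_i-m)$. Let $V=\langle|\zeta_{i,T}-m_T|^2\rangle$. We have
$$
\langle|S_i|^2\rangle\geq|A-m_\nu\Pi|^2+|a+m_T|^2+V,\qquad
\langle|\zeta_{i,T}|^2\rangle\geq V,
$$
$$
\langle|G_i|^2\rangle\geq\sigma^2V,\qquad
\langle G_i\cdot\Theta_i\rangle=-2\sigma V .
$$
We insert these relations and \eqref{GII} in \eqref{T}. The total
coefficient of $V$ is
$$
1+\big(2N-3-(\sigma+2)^2\big)+\sigma^2-2(k-2)\sigma=2(N-3-k\sigma)>0 .
$$
Hence $\cT\geq|A-m_\nu\Pi|^2+|a+m_T|^2$, and so
$|D\nu|^2\leq C(\cT+|m|^2)$. Finally, $\Psi=\sigma m+2m_T$ and $\sigma>1$,
so that $2m\cdot\Psi-|m|^2\geq|m|^2$. This proves \eqref{coercive} with
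$\delta=1$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{essential}]
We take $c_i=r_i^{k\sigma}$. Then $W>1$ in each of the balls
$B_{r_i}(y_i)$. Let $U$ be the ball $B_1$ with the centers removed.

We first account for the critical points of $u$. Both $\xi^2$ and
$\xi^2\Psi$ have the form $F(x,\nabla u(x))$, where $F(x,p)$ is smooth for
$x\in U$ and $p\neq0$, and is homogeneous of degree two in $p$. Extended by
zero to $p=0$, such a function is locally of class $C^{1,1}$. Thus, in $U$,
the field $\xi^2\Psi$ is $C^1$ and $\xi^2$ belongs to
$C^1\cap W^{2,2}_{\rm loc}$. In the same way, $\xi$ is locally Lipschitz.
The functions $\xi$, $\nabla\xi^2$ and $\xi^2\Psi$ vanish on $\{w=0\}$, and
hence so do $\nabla\xi$, $\Delta\xi^2$ and $\dv(\xi^2\Psi)$ almost
everywhere on that set.

Let $\eta$ be Lipschitz with compact support in $U$. We take $v=\xi\eta$ in
\eqref{stable} and integrate by parts:
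\begin{align*}
0&\leq\int_U\Big(\xi^2|\nabla\eta|^2+
\eta^2\big(|\nabla\xi|^2-\tfrac12\Delta\xi^2-g'(u)\xi^2\big)\Big)dx\\
&=\int_{\{w>0\}}\big(\xi^2|\nabla\eta|^2-\eta^2\,\xi L\xi\big)\,dx .
\end{align*}
By the definition of $\cT$ and one more integration by parts,
\begin{equation}\label{tested}
\int_{\{w>0\}}\xi^2\big(\eta^2\cT+2\eta\nabla\eta\cdot\Psi
-|\nabla\eta|^2\big)\,dx\leq0 .
\end{equation}

Choose $\eta=\omega\psi$, where
$$\omega=\min\{1,W^{-\delta/(k\sigma)}\}$$
and $\psi$ is Lipschitz with compact support in $U$. Almost everywhere on
$\{W\leq1\}$ we have $\nabla\omega=0$, and there we use $\cT\geq0$. On
$\{W>1\}$ we have $\nabla\omega=\delta\omega m$, and there we use
\eqref{coercive}. On the latter set we also have
$\omega^2\xi^2\geq\eps w^2$, by \eqref{compare} and $\delta\leq\sigma$.
Since $\omega\leq1$ and $|\Psi|+|m|\leq C\max_i|z_i|^{-1}$, inequality
\eqref{tested} gives
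\begin{equation}\label{last}
\int_{\{W>1\}}\psi^2\cA^2\,dx\leq C\int_Uw^2W^{2/k}
\Big(|\psi|\,|\nabla\psi|\max_i|z_i|^{-1}+|\nabla\psi|^2\Big)dx .
\end{equation}

Let $0\leq\chi\leq1$ be a fixed cutoff function with compact support in
$B_1$ and equal to $1$ in $B_{7/8}$. For small $\rho>0$, let
$0\leq\chi_\rho\leq1$ vanish within distance $\rho$ of the centers, be equal
to $1$ at distance greater than $2\rho$ from them, and satisfy
$|\nabla\chi_\rho|\leq C/\rho$. We take $\psi=\chi\chi_\rho$. As $w$ is
locally bounded, the $2\rho$-neighborhood of the centers contributes
$O(\rho^{N-2\sigma-2})$ to the right-hand side of \eqref{last}. This tends
to zero with $\rho$, by \eqref{exponents}. On the support of $\nabla\chi$
we have $|z_i|\geq1/8$ for all $i$, and so $W\leq C\sum_ic_i$. Letting
$\rho\to0$, we conclude that
$$
\int_{B_{7/8}\cap\{W>1\}}\cA^2\,dx\leq
C\Big(\sum_ic_i\Big)^{2/k}\int_{B_1\setminus B_{7/8}}w^2\,dx ,
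$$
which implies \eqref{packing}.
\end{proof}

\end{document}
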